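\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,titlesec}
\usepackage[margin=1in]{geometry}

\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{1em}{}
\titleformat{\subsubsection}[runin]{\normalfont\bfseries}{\thesubsubsection}{1em}{}

\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\tBun}{\widetilde{\mathrm{Bun}}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\Sat}{\mathrm{Sat}}
\newcommand{\sat}{\mathrm{sat}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
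\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\tp}{\widetilde{\mathfrak{p}}}
\newcommand{\tq}{\widetilde{\mathfrak{q}}}
\newcommand{\oZ}{\mathring{Z}}

\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Intersection cohomology of Drinfeld's compactification\\ over the Fargues--Fontaine curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct the intersection cohomology sheaf of Drinfeld's compactification $\tBun_P$ over the Fargues--Fontaine curve, with coefficients of characteristic $\ell\neq p$, for every parabolic subgroup $P=MU$ of a reductive $p$-adic group $G$ with simply connected derived group. We prove that it is Verdier self-dual, that it is universally locally acyclic over $\Bun_M$, and that the Hecke functors of $G$ and $M$ agree on it. As an application, we obtain the theorem of Braverman--Gaitsgory in the setting of Fargues--Scholze: the compactified Eisenstein functor intertwines Hecke operators, commutes with Verdier duality on each component, and takes nonzero Hecke eigensheaves to nonzero Hecke eigensheaves. No genericity is required of the parameter.
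\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Notation.} Let $E$ be a finite extension of $\mathbb{Q}_p$ with residue field $\mathbb{F}_q$. All v-stacks live over $*=\mathrm{Spd}\,\overline{\mathbb{F}}_q$. We write $X_S$ for the Fargues--Fontaine curve over $S$ and $\Div^{(n)}$ for the space of effective divisors of degree $n$, and we put $\Div^I=(\Div^{(1)})^I$ for a finite set $I$. Fix a prime $\ell\ne p$, an algebraic extension $\Lambda$ of $\mathbb{F}_\ell$, and a square root of $q$ in $\Lambda$. We abbreviate $D_{\text{\'et}}(-,\Lambda)$ to $D(-)$, ``$\ell$-cohomologically smooth'' to ``smooth,'' and ``universally locally acyclic'' to ``ULA.'' Local systems have finite rank.

Let $G$ be a connected reductive group over $E$ with simply connected derived group. Let $P=MU$ be a parabolic subgroup, with opposite $P^-=MU^-$ and $\mathfrak u=\mathrm{Lie}\,U$. Over a finite Galois extension $E'$ of $E$, choose a split maximal torus of $M$ and a Borel subgroup of $G$ lying between this torus and $P$. Let $2\rho$ and $2\rho_M$ be the sums of the positive roots of $G$ and $M$. Their difference $\chi=2\rho-2\rho_M$ is the character of $M$ on $\det\mathfrak u$.

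\subsection{Eisenstein series and Drinfeld's compactification.} For a smooth projective curve, the map $\Bun_P\to\Bun_G$ is not proper, and the naive Eisenstein functor defined by $\Bun_P$ does not commute with Verdier duality. Braverman and Gaitsgory \cite{BG} corrected this by means of Drinfeld's compactification
\[\Bun_M\xleftarrow{\ \tq\ }\tBun_P\xrightarrow{\ \tp\ }\Bun_G\]
and the functor
\begin{equation}\label{eis}
\Eis_{!*}(A)=\tp_!\big(\IC_{\tBun_P}\otimes\tq^*A\big).
\end{equation}
They proved that $\IC_{\tBun_P}$ is ULA over $\Bun_M$, and that $\Eis_{!*}$ intertwines the Hecke operators of $M$ and $G$. This is the basic source of Hecke eigensheaves with reducible eigenvalue. The purpose of this paper is to prove the same statements over the Fargues--Fontaine curve, where Fargues and Scholze \cite{FS} have geometrized the local Langlands correspondence.

\subsection{Eisenstein series over the Fargues--Fontaine curve.} The difficulty is that the kernel in \eqref{eis} has been missing. For general v-stacks there is no theory of constructible complexes stable under duality, and there is no decomposition theorem.

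Hamann \cite{Ham} pointed out this problem and worked around it for a Borel subgroup by using the naive functor. He showed that a Hecke operator applied to a naive Eisenstein series has a filtration with the expected graded pieces. Under genericity and regularity conditions on the parameter, he split this filtration and proved compatibility with Verdier duality. Hamann and Imai \cite{HI} computed the dualizing complex of $\Bun_P$. Hamann, Hansen and Scholze \cite{HHS} then established the geometry of $\tBun_P$ and proved that the extension by zero of the constant sheaf on $\Bun_P$ is ULA over $\Bun_M$. We rely on the results of \cite{HI} and \cite{HHS}.

In the introduction to \cite{HHS}, the authors say that they expect to construct $\IC_{\tBun_P}$ in a sequel, by adapting Gaitsgory's semi-infinite constructions and the geometry of the Ran space. To our knowledge that work has not appeared. The construction below is of a different kind and does not involve the Ran space.

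\subsection{Glued t-structures.} We stratify $\tBun_P$ by the full type of the defect. The strata are smooth. On each one we shift the standard t-structure by the dimension, and we glue as in \cite{BBD}. The sheaf $\IC_{\tBun_P}$ is the resulting intermediate extension.

Gluing t-structures along the defect stratification, in place of using an ambient perverse t-structure, is a technique of Gaitsgory \cite{Ga} on the affine Grassmannian and of Hayash \cite{Hay} on compactified Zastava spaces. Perverse t-structures on stratified v-stacks are also studied by Caraiani, Hamann and Zhang \cite{CHZ}, with a view to Igusa stacks. The definition by itself gives very little: it does not even show that the stalks are finite-dimensional.

\subsection{The Hecke property and moving defects.} The proof of the Hecke property in \cite{BG} uses the decomposition theorem. We replace it by the following observation. The defect points of a generalized reduction move, while the leg of a Hecke operator is prescribed. Requiring a defect point to sit at a leg therefore costs one more dimension. Along the locus where this happens, the inequalities defining the IC sheaf hold with two degrees to spare instead of one. This kills the groups $\mathrm{Ext}^1$ which could obstruct a splitting, and no constructibility is needed. For modular coefficients on an algebraic curve, compare the work of Achar, Dhillon and Riche \cite{ADR}.

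\subsection{Duality and Zastava spaces.} Self-duality does require constructibility, and we obtain it from the Zastava spaces of \cite{FM} and \cite{BFGM}, which were carried over to the present setting in \cite{HHS}. Factorization reduces a stratum with several defect points to strata with one. A stratum with one defect point is modeled on a homogeneous space over $\Div^{(1)}$, and a sheaf on $\Div^{(1)}$ is just a representation of the Weil group. Local constancy along such a stratum is thus automatic once the stalks are known to be finite. We prove finiteness, local acyclicity and self-duality together, by induction on strata.

\subsection{The plan and statement of results.} Section \ref{sec:sheaves} contains preliminaries on sheaves and two dimension estimates. In Section \ref{sec:drinfeld} we describe the defect stratification and define $\IC_{\tBun_P}$.

In Section \ref{sec:hecke} we introduce a stack $\cY$ of generalized reductions with poles at a finite set $I$ of legs. It carries Hecke functors $H_G^V$ and $H_M^V$, and it contains $\tBun_P\times\Div^I$ as a closed substack. The following is Theorem \ref{hecke}, together with Proposition \ref{compat}.

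\begin{theorem}
For every representation $V$ of $({}^LG)^I$ there is a canonical isomorphism
\[H_G^V\big(\IC_{\tBun_P}\boxtimes\Lambda\big)\overset{\sim}{\longrightarrow}H_M^V\big(\IC_{\tBun_P}\boxtimes\Lambda\big).\]
It is natural in $V$ and compatible with fusion and composition.
\end{theorem}

Section \ref{sec:zastava} sets up the Zastava charts. In Section \ref{sec:duality} we use them to prove the following (Theorem \ref{duality}).

\begin{theorem}
The sheaf $\IC_{\tBun_P}$ is Verdier self-dual and ULA over $\Bun_M$. Its cohomology sheaves are local systems on each stratum.
\end{theorem}

We end in Section \ref{sec:eis} with the application to Eisenstein series (Theorem \ref{eismain} and Corollary \ref{eigen}).

\begin{theorem}
The functor $\Eis_{!*}:D(\Bun_M)\to D(\Bun_G)$ satisfies $T_V\circ\Eis_{!*}\simeq\Eis_{!*}\circ T_{V|{}^LM}$. On objects supported on finitely many components, it commutes with Verdier duality and preserves the ULA property. It takes every nonzero Hecke eigensheaf on $\Bun_M$ to a nonzero Hecke eigensheaf on $\Bun_G$ with the induced eigenvalue.
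\end{theorem}

These results hold for every $\ell\neq p$. We do not treat coefficients of characteristic zero, and we do not compute the stalks of $\IC_{\tBun_P}$. Compatibilities between isomorphisms are understood in the homotopy category.

\section{Stratified v-stacks and their sheaves}\label{sec:sheaves}

In this section we collect the sheaf theory that we need. We use the six operations of \cite{Sch}, extended to Artin v-stacks in \cite[IV.1]{FS} and \cite{GHW}. We will use several times that a proper map which is bijective on geometric points is an isomorphism \cite[Lemma 12.5]{Sch}.

\subsection{Local acyclicity.} We recall the following facts from \cite[IV.2]{FS}. Here $\DD_f$ is the relative Verdier dual and $\DD$ the absolute one.
\begin{enumerate}
\item[(U1)] The ULA property is preserved by cones, base change and proper pushforward. It is local on the source for the smooth topology. A local system on a stack smooth over the base is ULA.
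\item[(U2)] Given $\cX\xrightarrow{g}\cX'\xrightarrow{f}\cS$, if $A$ is $g$-ULA and $B$ is $f$-ULA, then $A\otimes g^*B$ is $fg$-ULA, with dual $\DD_gA\otimes g^*\DD_fB$.
\item[(U3)] If $A$ is $f$-ULA, then its stalks are perfect, $\DD_fA$ is $f$-ULA, $A\simeq\DD_f\DD_fA$, and $R\mathscr{H}om(A,f^!B)\simeq\DD_fA\otimes f^*B$ for all $B$.
\end{enumerate}

\begin{lemma}\label{resolution}
A sheaf $F$ with a possibly infinite resolution $\cdots\to F_1\to F_0\to F\to 0$ by $f$-ULA sheaves is $f$-ULA.
\end{lemma}
\begin{proof}
We may assume that $f$ is a map of locally spatial diamonds. By definition we must check, after any base change, that $F$ is overconvergent and that $(fj)_!j^*F$ is perfect-constructible for each separated \'etale $j$ with $fj$ quasicompact. A cokernel of a map of overconvergent sheaves is overconvergent. Locally on the base, $(fj)_!$ has finite cohomological dimension. So $(fj)_!j^*F$ is bounded, and each of its cohomology sheaves is computed by a finite part of the resolution and is therefore constructible. This suffices since $\Lambda$ is a field.
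\end{proof}

\subsection{The t-structure attached to a function.}\label{tstr} By a \emph{stratification} of a small v-stack $\cX$ we mean an exhaustion by open substacks $\cU_0\subseteq\cU_1\subseteq\cdots$ in which each $\cU_{k-1}$ is the complement in $\cU_k$ of a closed substack $\Sigma_k$. We put $\Sigma_0=\cU_0$ and write $i_k:\Sigma_k\to\cX$ for the inclusions. Let $d:|\cX|\to\mathbb{Z}$ be locally constant on each stratum, and set
\[D_d^{\le0}=\{A: i_k^*A\in D^{\le-d}\text{ for all }k\},\qquad D_d^{\ge0}=\{A: i_k^!A\in D^{\ge-d}\text{ for all }k\}.\]
This is a t-structure on each $D(\cU_k)$ by \cite[1.4.10]{BBD}. Restriction to a smaller $\cU_k$ is t-exact, so it is also a t-structure on $D(\cX)=\lim D(\cU_k)$. It depends only on $d$, because $D_d^{\le 0}$ is defined by a condition on geometric stalks.

\subsubsection{}\label{deligne} Suppose that $\cX$ is an Artin v-stack and that the strata are smooth over $*$. Take $d$ to be the dimension of the stratum, and let $\cK=\cK_{\cX}$ be the intermediate extension of $\Lambda[\dim\Sigma_0]$. It is the unique extension which, for all $k>0$, satisfies
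\begin{align}
i_k^*\cK&\in D^{<-\dim\Sigma_k},\label{stalk}\\
i_k^!\cK&\in D^{>-\dim\Sigma_k}.\label{costalk}
\end{align}
We call these the \emph{stalk} and \emph{costalk conditions}. If $j:\cU_{k-1}\to\cU_k$ is the inclusion and $R=i_k^*j_*j^*\cK$, then by \cite[1.4.23]{BBD}
\begin{equation}\label{trunc}
i_k^*\cK\simeq\tau^{<-\dim\Sigma_k}R,\qquad i_k^!\cK\simeq(\tau^{\ge-\dim\Sigma_k}R)[-1].
\end{equation}
By smooth base change, the formation of $\cK$ and of $R$ commutes with smooth pullback, up to the shift by the relative dimension.

Since $i_k^!\DD=\DD i_k^*$, if an object satisfies the stalk condition then its dual satisfies the costalk condition. The corresponding statement with the two conditions exchanged is not formal, and it is the issue in Section \ref{sec:duality}.

\subsection{Two dimension estimates.} Say that a map $f$ has \emph{dimension at most $n$} if $f_!D^{\le0}\subseteq D^{\le2n}$. By adjunction, this holds for a representable smooth map of relative dimension $n$. The property passes to locally closed substacks of the source. To verify it, we may pass to a finite locally closed partition of the source or to a v-cover of the target.

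\begin{lemma}\label{purity}
Let $D:\cS\to\Div^{(r)}$ be a family of divisors. Let $i:\mathcal T\to\cS\times\Div^I$ be a locally closed embedding such that, at every geometric point of $\mathcal T$, at least $k$ of the points indexed by $I$ lie on $D$. Then $i^!\pr^*D^{\ge0}(\cS)\subseteq D^{\ge2k}(\mathcal T)$.
\end{lemma}
\begin{proof}
After a v-cover of $\cS$ the divisor $D$ is a sum of sections, and $\mathcal T$ lies in a finite union of closed substacks isomorphic to $\cS\times(\Div^{(1)})^{|I|-k}$. So $\pr\circ i$ has dimension at most $|I|-k$, and $(\pr\circ i)^!$ sends $D^{\ge0}$ to $D^{\ge-2(|I|-k)}$. Finally, $\pr^!$ is $\pr^*[2|I|]$ up to a local system of rank one.
\end{proof}

Fix a geometric point $z$ of $\Div^{(1)}$, with completed local ring $B^+_z$, fraction field $B_z$ and uniformizer $\xi$. We split $G$ by choosing an embedding of $E'$ in $B_z^+$. Let $N$ be the unipotent radical of the Borel subgroup. In the affine Grassmannian at $z$ we have the Schubert cells $\Gr^\mu$ and the orbits $S^\lambda$ of the loop group of $N$ through $\xi^\lambda$. Recall that $S^\lambda$ meets $\Gr^\mu$ only if $\lambda$ lies in the convex hull of the Weyl orbit of $\mu$.

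\begin{lemma}\label{mv}
For $\mu$ dominant, $S^\lambda\cap\Gr^\mu$ has dimension at most $\langle\rho,\lambda+\mu\rangle$. The same holds for $M$, with $\rho_M$ in place of $\rho$.
\end{lemma}
\begin{proof}
We use galleries, as in \cite{GL}. The cell $\Gr^\mu$ is a finite union of Iwahori orbits, each isomorphic to an Iwahori orbit in the affine flag variety. A reduced word identifies such an orbit with the space of chains $(c_0,\dots,c_r)$ in which $c_0$ is fixed and $c_k\ne c_{k-1}$ lies on the projective line of a prescribed type through $c_{k-1}$ \cite[VI.5]{FS}. Partition this space by the sequence of orbits of the loop group of $N$ that contain the $c_k$. Each of the lines meets exactly two orbits, one of them in a single point. So each piece is a tower whose steps are isomorphisms, $\mathbb{A}^1$-bundles or $\mathbb{G}_m$-bundles, and which case occurs is decided in the affine Weyl group. Thus the pieces are smooth, of the same dimensions as the corresponding pieces over $\mathbb{C}((t))$. The latter satisfy the bound by \cite[Theorem 3.2]{MV}.
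\end{proof}

\section{Drinfeld's compactification and its IC sheaf}\label{sec:drinfeld}

In this section we recall the stack $\tBun_P$, refine its defect stratification, and define our main object.

\subsection{The compactification.} An $S$-point of $\tBun_P$ consists of a $G$-bundle $\cF_G$ and an $M$-bundle $\cF_M$ on $X_S$, together with maps
\[\kappa^V:(V^U)_{\cF_M}\longrightarrow V_{\cF_G}\]
for all algebraic representations $V$ of $G$. These maps satisfy the Pl\"ucker relations and are injective on every geometric fiber. Let $\delta^{1/2}$ be the local system on $\Bun_M$ obtained by pulling back the character $|\cdot|^{1/2}$ of $E^\times$ along $\chi:\Bun_M\to\Bun_{\mathbb{G}_m}$, and put
\[\cL=\delta^{1/2}[-\deg\chi(\cF_M)].\]
The following is \cite[Theorem 1.2.2]{HHS} together with \cite[Proposition 1.1, Theorem 1.6]{HI}.

\begin{theorem}[Hamann--Hansen--Scholze, Hamann--Imai]\label{input}
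\leavevmode
\begin{enumerate}
\item The stack $\tBun_P$ is an Artin v-stack and $j_P:\Bun_P\to\tBun_P$ is an open embedding. The map $\tp$ is representable in locally spatial diamonds, locally of finite $\mathrm{dim.trg}$, and proper on the preimage of each component of $\Bun_M$.
\item The stack $\Bun_M$ is smooth with dualizing complex $\Lambda$. The stack $\Bun_P$ is smooth of dimension $-\deg\chi(\cF_M)$, and $\IC_{\Bun_P}:=j_P^*\tq^*\cL$ is Verdier self-dual.
\item The sheaf $j_{P!}\Lambda$ is ULA over $\Bun_M$.
\end{enumerate}
\end{theorem}

\subsection{The defect stratification.}\label{defect} At a geometric point of $\tBun_P$, saturating $\kappa$ gives a $P$-reduction $\cF_P$ of $\cF_G$. Let $\cF_M^{\sat}$ be its Levi quotient. Then $\cF_M$ is a modification of $\cF_M^\sat$ at finitely many points. At each closed point $z$ of the curve, there is a trivialization in which $\cF_M=\xi^{\nu_z}\cF_M^\sat$ for an $M$-\emph{antidominant} coweight $\nu_z$. This coweight is unique once $E'$ is embedded in $B_z^+$.

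If $V$ is irreducible of highest weight $\psi$, then $\kappa^V$ vanishes at $z$ to order $\langle\psi,\nu_z\rangle$. So $\nu_z$ is a nonnegative combination of simple coroots. Call a nonzero $M$-antidominant coweight with this property \emph{positive}. For positive $\nu$ we have
\[0<\langle2\rho,\nu\rangle\le\langle\chi,\nu\rangle,\]
so there are finitely many with a given value of $\langle\chi,\nu\rangle$. Note that the irreducible representations of highest weights $\chi$ and $2\rho$ are defined over $E$.

\begin{lemma}\label{semicont}
Let $s$ be a section of a vector bundle on $X_S$ which is nonzero on each geometric fiber. The locus where its divisor of zeros has degree at least $r$ is a closed subsheaf of $S$. On the locus where the degree is exactly $r$, this divisor defines a map to $\Div^{(r)}$. Given $(x_i)\in\Div^I(S)$, the locus where the part of the divisor supported on $\{x_i\}$ has degree at least $r$ is also closed.
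\end{lemma}
\begin{proof}
The condition that $s$ vanish along $D$ is closed in $S\times\Div^{(r)}$, so it defines a space proper over $S$. Its image is the first locus, and it is bijective over the second. The third locus is the union, over all $r_i\geq 0$ with $\sum r_i=r$, of the loci where $s$ vanishes along $\sum r_ix_i$.
\end{proof}

\subsubsection{} A \emph{type} $\tau$ is a finite multiset of Galois orbits of positive coweights. Each geometric point of $\tBun_P$ has a type, given by its nonzero $\nu_z$. For a type $\tau$ we choose representatives $\nu_1,\dots,\nu_m$. Order the types lexicographically by
\[\Big(\sum\langle\chi,\nu_i\rangle,\ -m,\ \sum\langle2\rho,\nu_i\rangle\Big),\]
breaking ties arbitrarily. Each type has finitely many predecessors.

Let $\Div'$ be the space $\Div^{(1)}$ for the field $E'$; it is a finite Galois cover of $\Div^{(1)}$. Let $\cH_\tau$ classify points $z_1,\dots,z_m$ of $\Div'$ and $M$-bundles $\cF_0,\dots,\cF_m$, where $\cF_{i-1}$ is a modification of $\cF_i$ at $z_i$ lying in the closure of the Schubert cell of $\nu_i$. Composing $\kappa$ with these modifications gives a map
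\[\overline\iota_\tau:\cH_\tau\times_{\cF_m,\Bun_M}\tBun_P\longrightarrow\tBun_P,\]
under which $\tq$ corresponds to $\cF_0$. It is proper, since both sides are componentwise proper over $\Bun_G$. Let $\widetilde\Sigma_\tau$ be the open substack of the source where the $z_i$ have distinct images in $\Div^{(1)}$, the modifications lie in the open cells, and the last factor lies in $\Bun_P$. Write $\iota_\tau$ for the restriction of $\overline\iota_\tau$ to $\widetilde\Sigma_\tau$.

\begin{proposition}\label{strata}
The points of type at most $\tau$ form an open substack $\cU_\tau$, and the points of type $\tau$ form a closed substack $\Sigma_\tau$ of $\cU_\tau$. The map $\widetilde\Sigma_\tau\to\Sigma_\tau$ is a finite Galois cover, and $\Sigma_\tau$ is smooth of dimension
\[-\deg\chi(\cF_M)-\sum\langle2\rho,\nu_i\rangle+m.\]
\end{proposition}
\begin{proof}
Outside $\widetilde\Sigma_\tau$, the map $\overline\iota_\tau$ produces points of type later than $\tau$. Indeed, a defect in the last factor increases the first invariant. Failing that, a collision decreases $m$. Failing that, passing to a smaller cell increases the third invariant. The first invariant is upper semicontinuous by Lemma \ref{semicont}, and the maps $\overline\iota_\tau$ are proper. This gives the first assertion, and shows that $\widetilde\Sigma_\tau$ is the full preimage of $\Sigma_\tau$.

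The stabilizer of $(\nu_i)$ in $\mathrm{Gal}(E'/E)^m\rtimes S_m$ acts simply transitively on the geometric fibers of the proper map $\widetilde\Sigma_\tau\to\Sigma_\tau$, so this map is a torsor. Finally, $\widetilde\Sigma_\tau$ is smooth over $\Bun_P$ of relative dimension $m-\sum\langle2\rho_M,\nu_i\rangle$, and $\deg\chi(\cF_M)=\deg\chi(\cF_M^\sat)-\sum\langle\chi,\nu_i\rangle$.
\end{proof}

\subsection{The sheaf.} We can now apply \ref{deligne} to the stratification by type.

\begin{definition}
The \emph{intersection cohomology sheaf} of $\tBun_P$ is
\[\IC=\IC_{\tBun_P}:=\cK_{\tBun_P}\otimes\tq^*\delta^{1/2}.\]
It is the unique extension of $\IC_{\Bun_P}$ satisfying \eqref{stalk} and \eqref{costalk}.
\end{definition}

\section{The Hecke property}\label{sec:hecke}

In this section we compare the Hecke functors of $G$ and $M$ on $\IC$. The formulation follows \cite[Section 4]{BG}. Part (3) of Theorem \ref{input} is not used here.

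\subsection{Reductions with poles.} Fix a finite set $I$. Let $\cY$ classify \emph{legs} $(x_i)\in\Div^I$ together with $(\cF_G,\cF_M,\kappa)$ as before, except that $\kappa$ may now have poles along the legs. It is the union of closed substacks on which the poles are bounded, one of which is $\tBun_P\times\Div^I$. By $D(\cY)$ we mean the category of objects supported on a bounded substack.

A geometric point $y$ still has a saturation and coweights $\nu_z$, which are now arbitrary antidominant coweights when $z$ is a leg. Let $m(y)$ be the number of points $z$ other than the legs with $\nu_z\ne0$, and put
\begin{align}
h(y)&=\sum_{z\in\{x_i\}}\langle\chi,\nu_z\rangle,\notag\\
d(y)&=-\deg\chi(\cF_M)-\sum_z\langle2\rho,\nu_z\rangle+m(y)\label{d1}\\
&=-\deg\chi(\cF_M^\sat)-\sum_z\langle2\rho_M,\nu_z\rangle+m(y).\label{d2}
\end{align}
On a bounded substack, twist the maps $\kappa^V$ of highest weights $\chi$ and $2\rho$ by a multiple of $\sum x_i$ so that they become regular. By Lemma \ref{semicont}, $h$ is bounded below and upper semicontinuous. Moreover, $m$, $h$ and $d$ are locally constant on the strata given by the degrees of the two divisors of zeros and the coincidences among their points and the legs. So \ref{tstr} applies.

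From now on, ``perverse'' on $\cY$ refers to the function $d$. For a function $\epsilon\ge0$ of $m$ and $h$, we say that an object has \emph{margin} $\epsilon$ if it lies in $D^{\le0}_{d+\epsilon}\cap D^{\ge0}_{d-\epsilon}$. Let $K$ and $K^\circ$ be the objects $\IC\boxtimes\Lambda$ and $(j_{P!}\IC_{\Bun_P})\boxtimes\Lambda$ on $\tBun_P\times\Div^I$, viewed in $D(\cY)$.

\begin{lemma}\label{margin}
The object $K$ has margin $\one_{m>0}$, and it has margin $2\cdot\one_{h>0}$.
\end{lemma}
\begin{proof}
There is nothing to prove over $\Bun_P$. Let $\Sigma$ be another stratum, and consider the locus in $\Sigma\times\Div^I$ where exactly $k$ of the defect points are legs. There $d=\dim\Sigma-k$, and $h>0$ if and only if $k>0$. By \eqref{stalk}, the $*$-restriction of $K$ to this locus lies in degrees at most
\[-\dim\Sigma-1=-d-(k+1).\]
By \eqref{costalk}, smooth base change and Lemma \ref{purity}, the $!$-restriction lies in degrees at least
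\[-\dim\Sigma+1+2k=-d+(k+1).\qedhere\]
\end{proof}

\subsection{Exactness of Hecke functors.} Let $V$ be a finite-dimensional representation of $({}^LG)^I$. Geometric Satake \cite[Chapter VI]{FS}, normalized using $\sqrt q$, attaches to it a sheaf $\Sat_G(V)$ on the local Hecke stack. Over a geometric point of $\Div^I$ this is a perverse sheaf on the product of the affine Grassmannians at the distinct legs.

We fix conventions by describing stalks. The stalk of the Hecke operator $T_V(A)$ at $\cF_G$ is the cohomology of $\Sat_G(V)(g)\otimes A(g\cF_G)$ over the space of modifications $g\cF_G$ at the legs. The same formula, with $\cF_M$ and $\kappa$ unchanged, defines an endofunctor $H_G^V$ of $D(\cY)$. For a representation $W$ of $({}^LM)^I$, the stalk of $H_M^W(A)$ is the cohomology of $\Sat_M(W)(g)\otimes A(\cF_G,\cF_M',\kappa)$ over the modifications $\cF_M'$ with $\cF_M=g\cF_M'$.

These functors are given by proper correspondences. They define commuting monoidal actions of rigid categories, so the adjoints of each are the functors attached to the dual representation. Write $W=\bigoplus_aW_a$, where $\Sat_M(W_a)$ is supported on modifications whose total pairing with $\chi$ is $a$. We also write $V$ for the restriction of $V$ to $({}^LM)^I$.

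\begin{proposition}\label{exact}
For any function $\epsilon(m)$, the functor $H_G^V$ is t-exact for $d+\epsilon(m)$. For any function $\epsilon(m,h)$, the functor $H_M^{W_a}$ is t-exact from the t-structure for $d+\epsilon(m,h)$ to the one for $d+\epsilon(m,h-a)$.
\end{proposition}
\begin{proof}
By adjunction it is enough to prove right t-exactness, which is a statement about stalks. Fix a geometric point $y$, and let $y'$ range over the modifications contributing to the stalk at $y$. Both correspondences preserve $m$, and the second satisfies $h(y')=h(y)-a$. So we may take $\epsilon=0$. Let $A\in D_d^{\le0}$. We write the argument for one leg $z$; with several distinct legs the estimates add.

For $H_G^V$, trivialize $\cF_P$ over $B_z^+$ so that $\cF_M=\xi^{\nu}\cF_M^\sat$ with $\nu=\nu_z$. Suppose that $y'$ is given by $g\in N(B_z)\xi^\lambda$, and let $\bar g$ be the image of $g$ in $M$. The saturation of $y'$ is $g\cF_P$, so the position $\nu'$ of $y'$ at $z$ is that of $\bar g^{-1}\xi^\nu$. This element lies in the semi-infinite orbit of $M$ through $\xi^{\nu-\lambda}$. Hence $\nu-\lambda$ is in the convex hull of the orbit of $\nu'$ under the Weyl group of $M$. As $\nu'$ is antidominant, $\langle2\rho,\nu'\rangle\le\langle2\rho,\nu-\lambda\rangle$, and \eqref{d1} gives
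\[d(y')\ge d(y)+\langle2\rho,\lambda\rangle.\]
On $S^\lambda\cap\Gr^\mu$ the complex $\Sat_G(V)\otimes A$ therefore lies in degrees at most $-d(y)-\langle2\rho,\lambda+\mu\rangle$. By Lemma \ref{mv}, its compactly supported cohomology lies in degrees at most $-d(y)$. Finitely many such pieces cover the support.

For $H_M^W$, trivialize $\cF_M$ so that $\cF_M^\sat=\xi^{-\eta}\cF_M$, where $\eta$ is the $M$-dominant conjugate of $\nu_z$. If $\cF_M'$ lies in the semi-infinite orbit through $\xi^\lambda$, then its position relative to $\cF_M^\sat$ lies in the one through $\xi^{\eta+\lambda}$. Now \eqref{d2} gives $d(y')\ge d(y)+\langle2\rho_M,\lambda\rangle$. Reversing the direction of modifications preserves perversity, so we conclude by Lemma \ref{mv} for $M$.
\end{proof}

\subsection{The open strata.} Let $\cY_a$ be the locus $h=a$, and let $\cY_a^\circ\subseteq\cY_a$ be the locus where also $m=0$. The latter is open in $\cY_a$, since it is where the total order of $\kappa$ in highest weight $\chi$ takes its least possible value. It is the stack of triples
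\[\big((x_i),\ \cF_P,\ \text{a modification }\cF_M\text{ of }\cF_P/U\text{ of degree }a\text{ at the legs}\big).\]
Indeed, this stack is the preimage of $\cY_a^\circ$ in the degree $a$ Hecke correspondence of $M$ over $\tBun_P\times\Div^I$. So over each bounded substack it maps properly to $\cY_a^\circ$, and the map is bijective on geometric points.

For $A\in D(\cY)$, let $\gr_a(A)$ be the zeroth perverse cohomology of $A|_{\cY_a^\circ}$.

\begin{proposition}\label{open}
There is a canonical isomorphism $c_V:\gr_a(H_G^VK)\simeq\gr_a(H_M^VK)$. Both sides are identified with $\Sat_M(V_a)\otimes\cL(\cF_M^\sat)$.
\end{proposition}
\begin{proof}
By Lemma \ref{margin}, the cone of $K^\circ\to K$ lies in $D^{\le0}$ for the function $d+2\cdot\one_{m=0}$. By Proposition \ref{exact}, so do its images under $H_G^V$ and $H_M^V$. We may therefore replace $K$ by $K^\circ$.

The description of $\cY_a^\circ$ gives
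\[(H_M^VK^\circ)|_{\cY_a^\circ}\simeq\Sat_M(V_a)\otimes\cL(\cF_M^\sat).\]
This is also the restriction of $H_M^{V_a}K$ to an open part of its support, so it is perverse. Next, a modification of $\cF_G$ which makes $\kappa$ nondegenerate is the same thing as a modification of $\cF_P$ with Levi quotient $\cF_M$. By base change,
\[(H_G^VK^\circ)|_{\cY_a^\circ}\simeq\CT_P(\Sat_G(V))\otimes\cL(\cF_M),\]
where $\CT_P$ is $*$-pullback to $\Gr_P$ followed by $!$-pushforward to $\Gr_M$.

Suppose that the legs are distinct and the modification has degree $a_i$ at $x_i$. Then $\chi(\cF_M)=\chi(\cF_M^\sat)(-\sum a_ix_i)$, so that\footnote{Here $\Lambda(1)$ is the cyclotomic character of the Weil group. To check the sign, take the case of Theorem \ref{input}(2) in which $\mathfrak u_{\cF_M}$ is a line bundle of degree one. It says that the dualizing complex of the space of sections of this line bundle is $|\cdot|^{-1}[2]$. Removing the zero section and dividing by $E^\times$ gives $\Div^{(1)}$, whose dualizing complex is $\Lambda(1)[2]$. So $|\cdot|$ pulls back to $\Lambda(-1)$ under $x\mapsto\mathcal O(x)$.}
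\[\cL(\cF_M)\otimes\cL(\cF_M^\sat)^{-1}\simeq\boxtimes_i\,\Lambda(a_i/2)[a_i].\]
Thus tensoring with this ratio turns $\CT_P$ into the normalized constant term functor. The latter corresponds under geometric Satake to restriction from ${}^LG$ to ${}^LM$, compatibly with fusion \cite[VI.9, VI.11, IX.7.1]{FS}.
\end{proof}

\subsection{The splitting.} We are ready to prove the main result of this section.

\begin{theorem}\label{hecke}
There is a unique morphism $\alpha_V:H_G^VK\to H_M^VK$ with $\gr_a(\alpha_V)=c_V$ for all $a$. It is an isomorphism, and it is natural in $V$.
\end{theorem}
\begin{proof}
Put $A=H_G^VK$ and $B_a=H_M^{V_a}K$. By Lemma \ref{margin} and Proposition \ref{exact}, these objects have margin $\one_{m>0}$. Moreover, $B_a$ is supported where $h\ge a$ and has margin $2\cdot\one_{h>a}$.

We construct $\alpha_V$ on the open substacks $\cY_{\le a}$ where $h\le a$, by induction on $a$. For $a\ll0$ all our objects vanish there. Suppose that we have an isomorphism between $A$ and $B_{<a}=\bigoplus_{b<a}B_b$ over $\cY_{\le a-1}$. Let $j$ and $i$ be the embeddings of $\cY_{\le a-1}$ and $\cY_a$ in $\cY_{\le a}$. The object $i^*B_{<a}$ lies in perverse degrees at most $-2$, and $i^!B_{<a}$ lies in perverse degrees at least $2$. By the excision triangles, for every perverse $A'$ on $\cY_{\le a}$ restriction gives bijections
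\begin{equation}\label{bij}
\Hom(B_{<a},A')\simeq\Hom(j^*B_{<a},j^*A'),\qquad\Hom(A',B_{<a})\simeq\Hom(j^*A',j^*B_{<a}).
\end{equation}
So our isomorphism and its inverse extend to maps $B_{<a}\to A\to B_{<a}$ whose composite is the identity. Hence
\[A|_{\cY_{\le a}}\simeq B_{<a}\oplus i_*C.\]
As a summand of $A$, the object $C$ has margin $\one_{m>0}$. It is therefore the intermediate extension of its restriction to $\cY_a^\circ$. That restriction is $\gr_a(A)$, because $\gr_a(B_{<a})=0$. In the same way, $B_a|_{\cY_a}$ is the intermediate extension of $\gr_a(H_M^VK)$. Thus $c_V$ extends uniquely to an isomorphism $C\simeq B_a|_{\cY_a}$, which completes the inductive step. Morphisms of perverse objects glue, so we obtain $\alpha_V$.

Now let $V'$ be another representation, and let $f:H_M^VK\to H_M^{V'}K$ satisfy $\gr_a(f)=0$ for all $a$. Suppose that $f$ vanishes on $\cY_{\le a-1}$. By \eqref{bij}, its only possible nonzero component on $\cY_{\le a}$ is the one between the summands of degree $a$. This is a map of intermediate extensions which vanishes on $\cY_a^\circ$, so it is zero. Hence $f=0$, which proves uniqueness and naturality.
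\end{proof}

\begin{proposition}\label{compat}
The isomorphisms $\alpha_V$ are compatible with restriction along $\Div^J\to\Div^I$ for every surjection $I\to J$. If $I=I_1\sqcup I_2$ and $V=V_1\boxtimes V_2$, then $\alpha_V$ is the composite
\[H_G^{V_1}H_G^{V_2}K\xrightarrow{\alpha_{V_2}}H_G^{V_1}H_M^{V_2}K\simeq H_M^{V_2}H_G^{V_1}K\xrightarrow{\alpha_{V_1}}H_M^{V_2}H_M^{V_1}K.\]
\end{proposition}
\begin{proof}
By uniqueness, it suffices to check both statements after applying $\gr=\bigoplus\gr_a$. Restriction to a diagonal preserves $d$, $m$ and $h$, so it is right t-exact. It takes the perverse sheaves of Proposition \ref{open} for $I$ to those for $J$. Hence it commutes with $\gr$ on our objects, and the first statement follows from the one for $c_V$.

A map between the sheaves of Proposition \ref{open} is determined by its effect on the cohomology of the fibers of $\cY_a^\circ\to\Bun_P\times\Div^I$. Indeed, the Satake fiber functor is faithful, with values in local systems \cite[VI.7]{FS}. So the second statement may be checked on the dense open locus where the legs in $I_1$ are disjoint from those in $I_2$.

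On this locus, let $A$ be $H_G^{V_2}K$ or $H_M^{V_2}K$, and let $H$ be $H_G^{V_1}$ or $H_M^{V_1}$. Where a leg in $I_1$ is a defect point, the stalks of $A$ lie in degrees at most $-d-2$, as in Lemma \ref{margin}. So the proof of Proposition \ref{open}, carried out at the legs in $I_1$ only, gives
\[\gr(HA)\simeq\Sat_M(V_1)\boxtimes\gr(A)\]
by the projection formula. This identification is functorial with respect to $c_{V_2}$, which comes from the local Hecke stack at the legs in $I_2$. The same holds with the indices exchanged. Thus the two arrows induce $\mathrm{id}\boxtimes c_{V_2}$ and $c_{V_1}\boxtimes\mathrm{id}$, and their composite is $c_V$ by the K\"unneth formula for $\CT_P$.
\end{proof}

\section{Zastava spaces}\label{sec:zastava}

In this section we construct smooth charts of $\tBun_P$ in which distinct defect points become independent. The constructions are those of \cite{BFGM}; see also \cite{HHS}. We give proofs of the forms that we need.

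\subsection{Factorization.} Let $Z^n$ classify points of $\tBun_P$ together with a $P^-$-reduction of $\cF_G$ whose Levi quotient is trivialized, subject to the following condition. For $V$ of highest weight $\chi$, the composite
\[\chi(\cF_M)\xrightarrow{\ \kappa^V\ }V_{\cF_G}\longrightarrow\mathcal O\]
with the projection to the $U^-$-coinvariants is nonzero on each geometric fiber, and its divisor $D$ has degree $n$. This gives a map $Z^n\to\Div^{(n)}$. We stratify $Z^n$ by type and write $\oZ^n$ for the open stratum.

At a geometric point we have
\[D=\sum_z\langle\chi,\nu_z\rangle\, z+D',\]
where $D'$ is the divisor of the saturated reduction. It is supported where $\cF_P$ fails to be transverse to the $P^-$-reduction. Call the point \emph{separated} if $D'$ contains no defect point.

Away from $D$, the map $\kappa$ is nondegenerate and transverse, so all the data are canonically trivial. If $D=D_1+D_2$ with $D_1$ and $D_2$ disjoint, we can therefore glue over the open cover of $X_S$ by their complements. This gives the \emph{factorization isomorphism}
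\begin{equation}\label{fact}
[Z^{n_1}\times Z^{n_2}]_{\mathrm{disj}}\simeq Z^{n_1+n_2}\times_{\Div^{(n_1+n_2)}}[\Div^{(n_1)}\times\Div^{(n_2)}]_{\mathrm{disj}},
\end{equation}
under which types are combined by union. Addition of disjoint divisors is \'etale, so the left side is \'etale over $Z^{n_1+n_2}$.

\begin{lemma}\label{level}
For $r\gg0$, the smooth group $M_r=M(\mathcal O_{rD})$ over $\Div^{(n)}$ acts on $Z^n$, preserving types. If the Levi quotient of the $P^-$-reduction is allowed to be an arbitrary $M$-bundle $\cF^-_M$, the resulting moduli space is the twist of $Z^n$ by the $M_r$-torsor $\cF_M^-|_{rD}$.
\end{lemma}
\begin{proof}
Let $B_D^+$ be the completion of the curve along $D$. By Beauville--Laszlo gluing, a point of $Z^n$ over $D$ is a pair $(u,g)$ of points of the Grassmannians of $U^-$ and $M$ along $D$, such that $\chi(g)$ has divisor $D$ and $u^{-1}g$ carries $V^U\otimes B_D^+$ into $V\otimes B_D^+$ for all $V$. This description proves the lemma with $M(B_D^+)$ in place of $M_r$.

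Projecting to the $U^-$-coinvariants, we see that $g$ maps $V^U\otimes B_D^+$ into itself. So on a geometric fiber the position of $g$ at each point is zero or positive, and it ranges over a finite set depending only on $n$. Hence $u^{-1}|_{V^U}$ has bounded poles. For $V$ large enough, the orbit map $U^-\to\Hom(V^U,V)$ is a closed embedding, so $u$ has bounded poles as well. Thus $Z^n$ lies in a bounded part of $\Gr_G\times\Gr_M$, on which a congruence subgroup acts trivially \cite[VI.2]{FS}. The smoothness of $M_r$ is proved in \cite[VI.1]{FS}.
\end{proof}

\subsection{Smooth charts.} Let $\Bun_M^+$ be the nonempty open substack of $M$-bundles $\cF$ for which all slopes of $\mathfrak u_{\cF}$ are positive. Let $\mathcal B$ classify a divisor $D\in\Div^{(n)}$, a point of $\Bun_M^+$, and a trivialization of the latter on $rD$. Put $W^n=Z^n\times_{\Div^{(n)}}\mathcal B$. By Lemma \ref{level} we obtain maps
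\begin{equation}\label{chart}
Z^n\longleftarrow W^n\longrightarrow\tBun_P
\end{equation}
which preserve types.

\begin{proposition}\label{charts}
Both maps in \eqref{chart} are smooth, and the first is surjective. Every geometric point of $\tBun_P$ lifts, for some $n$, to a point of $W^n$ whose image in $Z^n$ is separated.
\end{proposition}
\begin{proof}
The first map is a base change of $\mathcal B\to\Div^{(n)}$, which is smooth and surjective. The second is the composite of an $M_r$-torsor, an open embedding, and a base change of
\[\Bun_{P^-}\times_{\Bun_M}\Bun_M^+\longrightarrow\Bun_G.\]
The fibers of this last map are open in spaces of sections of the flag bundles $\cF_G/P^-$. Along such a section, the tangent bundle has a filtration with associated graded $\mathfrak u_{\cF_M^-}$, so its slopes are positive. By the Jacobian criterion \cite[Theorem IV.4.2]{FS}, the space of sections is smooth at such points.

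Now take a geometric point of $\tBun_P$, with defect points $z_1,\dots,z_m$ on the curve $X$. Choose another closed point $\infty$ and a trivialization of $\cF_G$ away from $\infty$; one exists, as recalled in the proof of \cite[Proposition III.3.1]{FS}. By \cite[Th\'eor\`eme 7.2]{BT}, $G$ has a split reductive subgroup which contains a maximal split torus of $M$ and whose roots are the non-multipliable relative roots. Its principal $\mathrm{SL}_2$ gives a map $\gamma:\mathbb{P}^1_E\to G/P^-$ along which the bundle associated to $\mathfrak u$ is a sum of line bundles of positive degree.

Choose $f:X\to\mathbb{P}^1_E$ with $f^*\mathcal O(1)=\mathcal O(k)$. For $g\in G(E)$, the map $g\gamma f$ is a $P^-$-reduction of the trivial bundle, and it induces one of $\cF_G$. The two Levi quotients differ by a modification at $\infty$ which is bounded independently of $k$ and $g$. So $\cF_M^-\in\Bun_M^+$ for $k\gg0$. Since $G(E)$ is Zariski dense in $G$, we can choose $g$ so that this reduction is transverse to $\cF_P$ at each $z_i$, and at one further point in case $m=0$. This is the required lift.
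\end{proof}

In particular, the strata of $W^n$ and $Z^n$ are smooth, and the sheaves $\cK$ on the three stacks in \eqref{chart} correspond to each other up to shift.

\section{Local acyclicity and Verdier duality}\label{sec:duality}

In this section we show that $\IC$ has the finiteness properties of its counterpart on an algebraic curve.

\subsection{Standard objects.} We begin with a supply of ULA sheaves on the boundary.

\begin{lemma}\label{standard}
Let $\tau$ be a type with $m$ elements and let $L$ be a local system on $(\Div')^m$. Then $\iota_{\tau!}L$ is ULA over $\Bun_M$.
\end{lemma}
\begin{proof}
Let $L'$ be the extension by zero of $L$ from the locus where the $z_i$ have distinct images in $\Div^{(1)}$. It has a finite resolution by restrictions of $L$ to intersections of twisted diagonals. These are smooth and closed, so $L'$ is ULA over $*$.

Let $C$ be the extension by zero of the constant sheaf from the locus in $\cH_\tau$ where all modifications lie in the open cells. The extension by zero of the constant sheaf on a Schubert cell is ULA \cite[Proposition VI.6.5]{FS}. So by (U2), $C$ is ULA over $\Bun_M\times(\Div')^m$ via $\cF_0$, and $C\otimes L'$ is ULA over $\Bun_M$.

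By Theorem \ref{input}(3) and base change, the pullback of $j_{P!}\Lambda$ to $\cH_\tau\times_{\Bun_M}\tBun_P$ is ULA over $\cH_\tau$. We conclude by (U1) and (U2), since
\[\iota_{\tau!}L\simeq\overline\iota_{\tau!}(C\otimes L'\otimes j_{P!}\Lambda)\]
and $\overline\iota_\tau$ is proper.
\end{proof}

\subsection{The induction on strata.} We now come to the second main theorem.

\begin{theorem}\label{duality}
The sheaf $\IC$ is ULA over $\Bun_M$, and its cohomology sheaves are local systems on each stratum. The self-duality of $\IC_{\Bun_P}$ extends uniquely to an isomorphism $\DD\IC\simeq\IC$.
\end{theorem}
\begin{proof}
Write $i_\tau$ for the embedding of $\Sigma_\tau$, and $\widetilde Z^n_\tau$ for the pullback of $\widetilde\Sigma_\tau$ to $Z^n$. We prove the following by induction on $\tau=\{\nu_1,\dots,\nu_m\}$.
\begin{enumerate}
\item[(a)] For each $n$, the restriction of $\cK_{Z^n}$ to $\widetilde Z_\tau^n$ is locally bounded, and its cohomology sheaves are pulled back from local systems on $(\Div')^m$.
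\item[(b)] The object $i_{\tau!}i_\tau^*\cK$ on $\tBun_P$ is ULA over $\Bun_M$.
\item[(c)] If $m>0$, then $\DD\cK$ satisfies the stalk condition along $\Sigma_\tau$.
\end{enumerate}
This will prove the theorem. Indeed, $\DD\IC$ always satisfies the costalk condition, so (c) identifies it with $\IC$.

For $m=0$, (a) is clear and (b) is Theorem \ref{input}(3). Let $m>0$. By induction, $\IC$ is ULA and self-dual on the union of the earlier strata. Since $\Bun_M$ is smooth, Proposition \ref{charts} shows that on the corresponding open part of every $Z^n$, the sheaf $\cK$ is ULA over $*$ and $\DD\cK$ satisfies the stalk condition.

Put $n_i=\langle\chi,\nu_i\rangle$. By \eqref{fact}, the separated points of type $\tau$ in $Z^n$ have the \'etale neighborhood
\begin{equation}\label{nbhd}
[Z^{n_1}\times\cdots\times Z^{n_m}\times\oZ^{n'}]_{\mathrm{disj}},\qquad n'=n-\textstyle\sum n_i.
\end{equation}
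The separated locus of $\widetilde Z_\tau^n$ lifts canonically to \eqref{nbhd}, with type $\{\nu_i\}$ in the $i$th factor.

\medskip\noindent\emph{Step 1: one defect point.} Suppose that $m=1$. Let $j$ be the embedding of $\cU_\tau\setminus\Sigma_\tau$ in $\cU_\tau$, and put $R=i_\tau^*j_*j^*\cK$. By (b) for the earlier types, $j_!j^*\IC$ is ULA. Since $j^*\IC$ is self-dual, (U3) shows that
\[j_*j^*\IC\simeq\DD(j_!j^*\IC)\]
is ULA, with dual $j_!j^*\IC$. In particular, $R$ has perfect stalks. The same is then true of its analogue on $Z^{n_1}$.

At a point of type $\tau$ in $Z^{n_1}$ we have $D'=0$. Hence $\widetilde Z_\tau^{n_1}$ is the Schubert cell of $\nu_1$ in the affine Grassmannian of $M$ over $\Div'$. The action and projection maps $M_r\times_{\Div^{(n_1)}}Z^{n_1}\to Z^{n_1}$ are smooth and preserve types, so the two pullbacks of $R$ are isomorphic. Therefore the pullback of $\cH^k(R)$ along the orbit map of $\xi^{\nu_1}$ comes from a sheaf on $\Div'$ with finite-dimensional stalk. Such a sheaf is a local system, because $\Div'$ is covered by a geometric point. The orbit map is smooth and surjective with geometrically connected fibers \cite[Proposition VI.2.4]{FS}. So $\cH^k(R)$ is itself pulled back from this local system.

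The projection from \eqref{nbhd} to $Z^{n_1}$ is smooth. By \eqref{trunc}, statement (a) therefore holds on the separated locus. By Proposition \ref{charts}, the complex $R$ on $\Sigma_\tau$ is locally bounded and its cohomology sheaves are local systems. By \eqref{trunc}, the same holds for $i_\tau^!\cK$. Now dualize the triangle
\[i_{\tau*}i_\tau^!\cK\longrightarrow\cK\longrightarrow j_*j^*\cK.\]
The dual of the last term vanishes on $\Sigma_\tau$, so $i_\tau^*\DD\cK\simeq\DD(i_\tau^!\cK)$. On the smooth stack $\Sigma_\tau$, the dual of a local system in degree $k$ is a local system in degree $-k-2\dim\Sigma_\tau$. So (c) follows from \eqref{costalk}.

\medskip\noindent\emph{Step 2: several defect points.} Suppose that $m\ge2$. Each type $\{\nu_i\}$ precedes $\tau$. Shrink the $i$th factor of \eqref{nbhd} to its open part of type at most $\{\nu_i\}$, and let $A$ be the external product of the sheaves $\cK$ on the factors. By induction and (U2), $A$ is ULA over $*$, and $\DD A$ is the external product of the sheaves $\DD\cK$. So both $A$ and $\DD A$ satisfy the stalk condition. Since $A\simeq\DD\DD A$, the object $A$ also satisfies the costalk condition. Thus $A$ is the sheaf $\cK$ of \eqref{nbhd}. This proves (a) on the separated locus, and it proves (c) by Proposition \ref{charts}.

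\medskip\noindent\emph{Step 3: extension from the separated locus.} In either case, every point of $\Sigma_\tau$ has a separated lift. Hence $i_\tau^*\cK$ is locally bounded and its cohomology sheaves are local systems. By \eqref{chart}, the same holds on all of $\widetilde Z_\tau^n$.

Saturation defines a smooth map $\widetilde Z_\tau^n\to\oZ^{n'}\times(\Div^{(1)})^m$. The non-separated points form the preimage of the closed locus where some $z_i$ lies on $D'$. By Lemma \ref{purity}, the $!$-restriction of a local system to this preimage lies in degrees at least $2$. So an isomorphism of local systems on the separated locus extends to $\widetilde Z_\tau^n$. This proves (a).

\medskip\noindent\emph{Step 4: local acyclicity.} It suffices to prove (b) after pullback to each $W^n$. Let $F$ be a cohomology sheaf of $\cK$ on the stratum of type $\tau$ in $W^n$. Let $\pi$ be the pullback of the cover $\widetilde\Sigma_\tau\to\Sigma_\tau$, and let $\Gamma$ be its Galois group. By (a), the extension by zero of $\pi_*\pi^*F$ is the pullback of some $\iota_{\tau!}L$. It is ULA over $\Bun_M$ by Lemma \ref{standard}. A resolution of the trivial module by finite free $\Lambda[\Gamma]$-modules gives a resolution of $F$ by finite sums of copies of $\pi_*\pi^*F$. So the extension by zero of $F$ is ULA by Lemma \ref{resolution}. This proves (b).
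\end{proof}

\section{Eisenstein series and Hecke eigensheaves}\label{sec:eis}

In this section we apply the preceding results to the functor \eqref{eis}. It is the direct sum of functors $\Eis^\beta_{!*}$ indexed by the components $\beta$ of $\Bun_M$. We use the same notation for its base change to $\Div^I$.

\subsection{The compactified Eisenstein functor.}

\begin{theorem}\label{eismain}
Let $A\in D(\Bun_M)$.
\begin{enumerate}
\item For every representation $V$ of $({}^LG)^I$ there is an isomorphism
\[T_V(\Eis_{!*}A)\simeq\Eis_{!*}(T_{V|{}^LM}A)\]
in $D(\Bun_G\times\Div^I)$. It is natural in $A$ and $V$, and compatible with fusion and composition.
\item For each $\beta$ we have $\DD(\Eis_{!*}^\beta A)\simeq\Eis_{!*}^\beta(\DD A)$.
\item If $A$ is ULA over $*$, then so is each $\Eis_{!*}^\beta A$.
\end{enumerate}
\end{theorem}
\begin{proof}
For $F\in D(\cY)$, tensor $F$ with the pullback of $A$, take the $*$-pushforward to $\Bun_G\times\Div^I$ from the part of $\cY$ over each component of $\Bun_M$, and form the direct sum. Call the result $\Phi(F)$. Both $H_G^VK$ and $H_M^VK$ are proper pushforwards from bounded Hecke correspondences over $\tBun_P$, and these correspondences are componentwise proper over $\Bun_G\times\Div^I$. So proper base change and the projection formula give
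\[\Phi(H_G^VK)\simeq T_V(\Eis_{!*}A),\qquad\Phi(H_M^VK)\simeq\Eis_{!*}(T_{V|{}^LM}A).\]
Now (1) follows from Theorem \ref{hecke} and Proposition \ref{compat}.

The dualizing complex of $\Bun_M$ is trivial, so $\DD_{\tq}\IC\simeq\IC$ by Theorem \ref{duality}. By (U3),
\[\DD(\IC\otimes\tq^*A)\simeq R\mathscr{H}om(\IC,\tq^!\DD A)\simeq\IC\otimes\tq^*\DD A.\]
Since $\tp$ is proper over each component, (2) follows. Statement (3) follows from Theorem \ref{duality}, (U2) and (U1).
\end{proof}

\subsection{Hecke eigensheaves.} Let $\phi:W_E\to{}^LM(\Lambda)$ be an $L$-parameter. A \emph{Hecke eigensheaf} with eigenvalue $\phi$ is an object $A\in D(\Bun_M)$ with isomorphisms $T_W(A)\simeq A\boxtimes W_\phi$ for all $I$ and all representations $W$ of $({}^LM)^I$, natural in $W$ and compatible with fusion and composition. Here $W_\phi$ is the local system on $\Div^I$ obtained from $W$ and $\phi$.

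\begin{corollary}\label{eigen}
If $A$ is a nonzero Hecke eigensheaf on $\Bun_M$ with eigenvalue $\phi$, then $\Eis_{!*}A$ is a nonzero Hecke eigensheaf on $\Bun_G$ whose eigenvalue is the composite of $\phi$ with ${}^LM\to{}^LG$.
\end{corollary}
\begin{proof}
The eigensheaf structure comes from Theorem \ref{eismain}(1). It remains to find a nonzero stalk.

Let $\zeta$ be the sum of the coroots in $U$. It is a central cocharacter of $M$ over $E$ with positive weights on $\mathfrak u$. The Hecke operators attached to $\pm\zeta$ are pullbacks along twisting by $\zeta$ at the leg, so the support of $A$ is stable under these twists. Let $V$ have highest weight $\chi$. Its highest weight line has larger $\zeta$-weight than the rest of $V$. After twisting enough times, we thus find a geometric point $\cF_M$ at which $A$ is nonzero and for which
\[V_{\cF_M}=\chi(\cF_M)\oplus\mathcal E,\]
with all slopes of $\mathcal E$ less than $\deg\chi(\cF_M)$.

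Let $\beta$ be the component of $\cF_M$ and let $\cF_G$ be the induced bundle. Consider a point $(\cF_M',\kappa')$ of $\tBun_P$ over $\cF_G$, with $\cF_M'$ in $\beta$. The line bundle $\chi(\cF_M')$ has the same degree as $\chi(\cF_M)$, so it admits no nonzero map to $\mathcal E$, and $\kappa'$ maps it isomorphically onto $\chi(\cF_M)$. Hence $\kappa'$ has no defect. As $G/P$ embeds in $\mathbb{P}(V)$, it is the reduction induced from $\cF_M$. So the fiber of $\tp$ over $\cF_G$ in the component $\beta$ is a single point, lying in $\Bun_P$. By proper base change, the stalk of $\Eis_{!*}^\beta A$ at $\cF_G$ is a shift of the stalk of $A$ at $\cF_M$.
\end{proof}

Suppose that $G$ is quasi-split and $P$ is a Borel subgroup, so that $M$ is a torus. Every parameter $\phi$ for $M$ has a Hecke eigensheaf, which is a local system of rank one (see \cite{Zou} and \cite[Section 1.2]{Ham}). Corollary \ref{eigen} therefore attaches a nonzero Eisenstein eigensheaf to every toral parameter of $G$, including the trivial one. Each of its summands indexed by a component $\beta$ is ULA, and is Verdier dual to the corresponding summand for the inverse parameter.

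\end{document}
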